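# Exact FDR control at Bayes-optimal power in high-dimensional regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ahn, Lin and Mei asked whether a variable selection procedure can control the false discovery rate (FDR) in finite samples, for every conditional law of the response, and still attain Bayes-optimal power in the high-dimensional Bayesian linear model. They conjectured that this is possible for isotropic Gaussian designs and i.i.d. priors. We prove that it is, and we prove their replica prediction for thresholding the local false discovery rate. We also allow correlated and non-Gaussian designs, nonlinear responses, and priors with arbitrary dependence. In this generality, every rule that controls the posterior FDR can be made exactly valid at a vanishing cost in power. Conversely, at all but a vanishing fraction of sample sizes, no valid rule does asymptotically better.

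## 1. The problem and previous work

In model-X variable selection the law of the covariates is known, and the conditional law of the response is arbitrary. Knockoffs [2, 4] control the FDR in this setting. We ask how much power is possible under that guarantee, when the sample size and the number of signals are proportional to the dimension.

The best previous results known to us are the following.

- The limiting power of knockoffs and of the conditional randomization test is known for particular statistics [18, 19].
- Hidmi and Weinstein [6] find the optimal ranking among univariate functions of the Lasso estimate.
- Spector and Fithian [15] find the asymptotically optimal knockoff statistic under a local dependence condition. Their comparison class consists of knockoff statistics.
- Ahn, Lin and Mei [1] compare with all procedures. They ask: *"Is there a procedure that controls FDR from finite samples and achieves near-optimal power under well-specified Bayesian linear models?"* For isotropic Gaussian designs and i.i.d. priors, they conjecture an affirmative answer from a non-rigorous replica calculation.
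- In that model, the limiting mutual information and estimation error are known [3, 13]. Sáenz and Sur [14] obtain posterior marginals for strongly log-concave priors, which excludes an atom at zero.

Our starting point is an idea of Chakraborty, Lee and Katsevich [5]. In a normal means problem, they show that masking is asymptotically free if the amount masked tends to infinity but is a vanishing fraction of the data. The first condition makes calibration accurate, and the second leaves learning unharmed.

We apply this idea to the columns of a design matrix, hiding $k$ of the $p$ columns at a time, with $1\ll k\ll p$. Both halves need new arguments. The learner is now an arbitrary posterior, and calibration must hold for an arbitrary response.

Our calibration also borrows from cross-weighting [7], conditional estimation of false discoveries [10], and Fourier estimation of the null proportion [8]. The use of reverse hypercontractivity in a converse follows [9].

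## 2. Setting and results

We observe $D=(X,Y)$, consisting of $n$ i.i.d. copies of $(x,y)\in\mathbb R^p\times\mathbb R$, with $p\ge3$. Fix $M\ge2$ and $\alpha\in(0,1)$. The known law $P_X$ of $x$ is of one of two types.

- **(G)** $x\sim N(0,\Sigma)$, where $\Theta=\Sigma^{-1}$ has unit diagonal and $\|\Theta\|_{\rm op}\le M$. The unit diagonal is a choice of units.
- **(S)** There is a graph of maximum degree at most $M$ such that each $x_j$ is independent of the other coordinates given its neighbours. Also $|x_j|\le M$ and $\operatorname{Var}(x_j\mid x_{-j})\ge1/M$.

Let $\mathcal M$ be the set of all laws of $(x,y)$ with marginal $P_X$. For $P\in\mathcal M$, put
$$\mathcal H_0=\{j:y\perp x_j\mid x_{-j}\},\qquad \mathrm{FDP}(R)=\frac{|R\cap\mathcal H_0|}{|R|\vee1}.$$
A possibly randomized rule $R\subseteq[p]$ is **valid** if $E_P\mathrm{FDP}(R)\le\alpha$ for every $P\in\mathcal M$.

Power is measured in a working model:
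$$\beta\sim\Pi,\qquad y\mid x,\beta\sim q(\cdot\mid\eta),\qquad \eta=x^\top\beta/\sqrt p .$$
Here $\beta$ is independent of $X$. Unsubscripted expectations refer to this model. We make the following assumptions on it.

- **Response.** Either $y$ is $\eta$ plus independent noise with a positive density and finite variance, or $y\in\{\pm1\}$ and $\partial_\eta q(1\mid\eta)>0$. In both cases $\log q$ is $C^2$ in $\eta$ and $|\partial_\eta^2\log q|\le M$. Linear, logistic and probit regression qualify.
- **Prior.** $E\exp(\beta_j^2/M)\le2$ for each $j$, and $\Pi(E[\eta^2\mid\beta]>M)\le M/p$. No independence or symmetry is assumed.
- **Regime.** $p/M\le n\le Mp$.

Constants $C,c>0$ depend only on $M$ and $q$.

Define the local false discovery rates, the posterior FDR and the power by
$$f_j=P(\beta_j=0\mid D),\qquad \alpha_R(D)=E\Big[\frac{\sum_{j\in R}f_j}{|R|\vee1}\,\Big|\,D\Big],\qquad \mathrm{Pow}(R)=\frac1pE|R\cap\operatorname{supp}\beta|.$$
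Bayes' formula defines $f_j$ for every data set; for a binary working model, first replace $y$ by its sign. Let

- $\mathrm{OPT}_{\rm freq}$ be the supremum of $\mathrm{Pow}$ over valid rules;
- $\mathrm{OPT}_{\rm post}$ be the supremum over rules with $\alpha_R(D)\le\alpha$ for all $D$;
- $\mathrm{OPT}_{\rm Bayes}$ be the supremum over rules with $E\alpha_R(D)\le\alpha$.

The third is at least as large as the other two, and is the benchmark of [1]. The second is attained by selecting the variables with the smallest $f_j$, as in [12, 16], with the number selected possibly randomized.

Finally, let
$$b(\Pi)=\frac1pE\sum_{j:\beta_j\ne0}\min\Big\{1,\frac1{\beta_j^2\log p}\Big\}.$$
This tends to zero if, for example, all coordinates have the same fixed marginal law.

**Theorem 1 (validity is asymptotically free).** Let $R^\circ$ be any rule with $\alpha_{R^\circ}(D)\le\alpha$ for all $D$. The rule $\widehat R$ constructed in Section 5 is valid, and
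$$\mathrm{Pow}(\widehat R)\ge\mathrm{Pow}(R^\circ)-\frac C\alpha\Big(b(\Pi)+\frac1{\log p}\Big)^{1/2}.$$

**Theorem 2 (the optimal power).** Let $p\to\infty$ with $M,q,\alpha$ fixed and $b(\Pi)\to0$.

(a) For every fixed $\varepsilon>0$, uniformly in $n\in[p/M,Mp]$,
$$\mathrm{OPT}_{\rm post}(n)-o(1)\le\mathrm{OPT}_{\rm freq}(n)\le\mathrm{OPT}_{\rm post}(n+\lceil\varepsilon p\rceil)+o(1).$$

(b) For all but $o(p)$ of these sample sizes, $\mathrm{OPT}_{\rm freq}(n)=\mathrm{OPT}_{\rm post}(n)+o(1)$.

(c) Along any sequence for which the empirical distribution of the $f_j$ converges weakly in probability to a deterministic law, all three optima differ by $o(1)$.

Now consider the model of [1]. Let $\Sigma=I$, let $n/p\to\delta\in(0,\infty)$, and let the noise be $N(0,\sigma_p^2)$ with $\sigma_p\to\sigma>0$. Allowing $\sigma_p$ to vary covers their normalization by $\sqrt n$. Let the $\beta_j$ be i.i.d. from a fixed sub-Gaussian law $\pi$ with $0<\pi(\{0\})<1$.

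For independent $\beta_0\sim\pi$ and $Z\sim N(0,1)$, let $I(r)$ be the mutual information between $\beta_0$ and $\sqrt r\beta_0+Z$. Put
$$J(e)=\inf_{r\ge0}\{re/2-I(r)\}-\frac\delta2\log(\sigma^2+e),\qquad 0\le e\le E\beta_0^2 .$$
Assume that $J$ has a unique maximizer $e_*$. This makes the replica prediction well defined, and it holds for almost every $\delta$ [3]. Set
$$\tau_*^2=(\sigma^2+e_*)/\delta,\qquad \ell=P(\beta_0=0\mid\beta_0+\tau_*Z).$$

**Theorem 3 (the Ahn–Lin–Mei problem).** In this model, the empirical distribution of the pairs $(\mathbf 1\{\beta_j=0\},f_j)$ converges weakly in probability to the law of $(\mathbf 1\{\beta_0=0\},\ell)$. If $R^\circ$ attains $\mathrm{OPT}_{\rm post}$, then the valid rule $\widehat R$ has power $\mathrm{OPT}_{\rm Bayes}-o(1)$.

The variable $\ell$ has no atoms, being a nonconstant analytic function of a variable with a density. Hence, whenever $P(\ell\le t)>0$, the rule $\{j:f_j\le t\}$ has limiting FDP $P(\beta_0=0\mid\ell\le t)$ and limiting true positive proportion $P(\ell\le t\mid\beta_0\ne0)$. This is the replica prediction of [1].

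**Scope.** Some condition like $b(\Pi)\to0$ is necessary. If every $\beta_j=1/p$ in the isotropic linear model, then $\mathrm{OPT}_{\rm post}=1$. But the data are within $o(1)$ of the global null in total variation, so $\mathrm{OPT}_{\rm freq}\le\alpha+o(1)$.

The results are information-theoretic: our procedure uses exact posteriors, and its error bound decays slowly. We answer the question of [1] with a new procedure and do not analyse their algorithms.

## 3. Preliminaries

**Thinning.** Keep the output of a rule $R$ with probability $\min\{1,\alpha/\alpha_R(D)\}$, and otherwise output $\emptyset$. The result has posterior FDR at most $\alpha$. Hence, for every rule $R$,
$$\mathrm{OPT}_{\rm post}\ge\mathrm{Pow}(R)-\alpha^{-1}E(\alpha_R(D)-\alpha)_+ .\tag{1}$$

**Regular coefficients.** Call $\beta$ *regular* if $\|\beta\|_\infty^2\le2M\log p$ and $E[\eta^2\mid\beta]\le M$. This fails with probability at most $(M+2)/p$.

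**The score.** Let $s=\partial_\eta\log q(y\mid\eta)$. Integrating the inequality $q(y\mid\eta+t)\ge q(y\mid\eta)e^{ts-Mt^2/2}$ over $y$ gives
$$E[e^{ts}\mid x,\beta]\le e^{Mt^2/2},\qquad\text{and so}\qquad E[s^2\mid x,\beta]\le M.\tag{2}$$

**Rounding the response.** Let $Q(y)$ be $\lfloor n^2y\rfloor$, clipped to $[-n^4,n^4]$. It takes at most $L=2n^4+1$ values. It determines $\operatorname{sgn}y$, where $\operatorname{sgn}0=1$.

In the additive case, draw $y'$ uniformly from $n^{-2}[Q(y),Q(y)+1)$. In the binary case, let $y'=\operatorname{sgn}Q(y)$. Given a regular $\beta$,
$$\mathrm{TV}\big(\operatorname{law}(X,Y),\operatorname{law}(X,Y')\big)\le C/n.\tag{3}$$
In the binary case the two laws agree. In the additive case the distance per row is at most $n^{-2}E|s|+P(|y|\ge n^2\mid\beta)\le Cn^{-2}$.

**Residuals.** In case (G), put $u=\Theta x$ and $\Gamma_B=\Theta_{BB}$, and call every $B\subseteq[p]$ *admissible*.

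In case (S), apply the randomized probability integral transform to $x_j$, conditionally on its neighbours. Then apply the standard normal quantile function to obtain $u_j$. Use independent auxiliary uniforms for different entries. Given its neighbours, $x_j$ is a nondecreasing function of $u_j$. Call $B$ admissible if it is an independent set of the graph, and put $\Gamma_B=I$.

In both cases, for admissible $B$,
$$u_B\sim N(0,\Gamma_B)\ \text{ independently of }x_{-B},\tag{4}$$
and $\Gamma_B$ is a correlation matrix of norm at most $M$.

Write $U_j=(u_{ij})_{i\le n}$. The **masked data** for the block $B$ are
$$S_B=(X_{-B},Q(Y)).$$

## 4. Masking a few columns does not change the posterior

**Proposition 4.** There is $c_0\in(0,1/9]$, depending only on $M$, with the following property. Let $g=g(\beta)\in[0,1]$, fix $j$, and let $B$ be a uniformly random $k$-subset of $[p]$ containing $j$, independent of everything else. Then, with the inner expectations computed for fixed $B$,
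$$E\big(E[g\mid D]-E[g\mid S_B,U_j]\big)^2\le Ckp^{-c_0}.$$

We may assume that $p$ is large. The left side is a difference of two Bayes risks for a loss in $[0,1]$, so conditioning $\Pi$ on regularity changes it by at most $C/p$. Throughout this section we therefore assume that $\beta$ is always regular and that $E\exp(\beta_l^2/M)\le4$ for all $l$.

We first treat a single masking step.

**Lemma 5.** Let $O(x)$ be a statistic. Let $O_l(x)$, for $l$ in a set of size at most $p$, be functions of $O(x)$. Put
$$F=E[g\mid(O(x_i),Q(y_i))_{i\le n}],\qquad D_l=(O_l(x_i),Q(y_i))_{i\le n},\qquad F_l=E[g\mid D_l].$$
Suppose that for each $l$ there is a *refresh* $x\mapsto x^l$, using only $x$ and fresh noise, such that:

1. The pair $(x,x^l)$ is exchangeable, $O_l(x^l)=O_l(x)$, and $O(x^l)$ is a function of $O_l(x)$ and the noise.
2. We have $\beta^\top(x^l-x)=a_lZ_l$. Here $a_l$ is a fixed linear form in $\beta$ whose coefficients have $\ell^1$ norm at most 3. The variable $Z_l$ does not depend on $\beta$, and $E\exp(Z_l^2/C)\le2$.
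3. The variables $\zeta_l=E[Z_l\mid x]$ satisfy $E(\sum_lt_l\zeta_l)^2\le C\sum_lt_l^2$ for all real $t_l$.

If the constants in these conditions depend only on $M$, then $\sum_lE(F-F_l)^2\le Cp^{1-c_0}$.

*Proof.* Define
$$\rho_l(x,y)=\frac{E_{\rm noise}\,q(y\mid\beta^\top x^l/\sqrt p)}{q(y\mid\beta^\top x/\sqrt p)}.$$
By exchangeability, given $\beta$, this is the density of $(x^l,y)$ with respect to the law of $(x,y)$. In particular, it has mean one.

With $d=a_lZ_l/\sqrt p$, the logarithm of the ratio before averaging over the noise is $sd+R$, where $|R|\le Md^2/2$. Both $s$ and $Z_l$ are sub-Gaussian, and $a_l^2\le C\log p$. The inequality $|e^v-1-v|\le v^2e^{|v|}/2$ therefore gives
$$\big\|\rho_l-1-a_ls\zeta_l/\sqrt p\big\|_2\le Ca_l^2/p,$$
where the norm is conditional on $\beta$. By (2) and condition 3,
$$\|\rho_l-1\|_2^2\le Ca_l^2/p,\qquad\Big\|\sum_l(\rho_l-1)\Big\|_2\le C\log p.\tag{5}$$

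*Step 1: refreshing one row.* Let $F^{il}$ be $F$ evaluated after applying refresh $l$ to row $i$. Write $\rho_{il}=\rho_l(x_i,y_i)$.

The variable $F^{il}$ is a function of independent noise and of the data defining $F$. So $F-F^{il}$ is orthogonal to $g-F$, and
$$E(F-F^{il})^2=E(g-F^{il})^2-E(g-F)^2=E[(g-F)^2(\rho_{il}-1)].$$
Sum over $i$ and $l$. Given $\beta$, the sums $\sum_l(\rho_{il}-1)$ are independent and centered. Thus (5) yields
$$\sum_{i,l}E(F-F^{il})^2\le E\Big|\sum_i\sum_l(\rho_{il}-1)\Big|\le C\sqrt p\log p.\tag{6}$$

*Step 2: conditioning on $\beta$.* Put $\bar F_l=E[F\mid D_l,\beta]$ and $\sigma_l^2=E(F-\bar F_l)^2$. Given $(D_l,\beta)$, the variables $O(x_i)$ are independent, and $F^{il}$ does not depend on $O(x_i)$. The Efron–Stein inequality gives $\sigma_l^2\le\sum_iE(F-F^{il})^2$. By (6) and Cauchy–Schwarz,
$$\frac1p\sum_l\sigma_l\le Cp^{-1/4}\sqrt{\log p}.\tag{7}$$

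*Step 3: removing $\beta$.* Let $F^l$ be $F$ evaluated after applying refresh $l$ to every row. This operation leaves $\bar F_l$ unchanged. By Cauchy–Schwarz and (5),
$$E[|F^l-\bar F_l|\mid\beta]=E\Big[|F-\bar F_l|\prod_i\rho_{il}\,\Big|\,\beta\Big]\le e^{C_1a_l^2}E[(F-\bar F_l)^2\mid\beta]^{1/2}.$$
The left side is also at most 1. By convexity and condition 2, $P(a_l^2>t)\le4e^{-t/(9M)}$.

Now $F^l$ depends only on $D_l$ and independent noise, while $F_l=E[F\mid D_l]$. Therefore
$$E(F-F_l)^2\le E(F-F^l)^2\le E|F-F^l|\le(1+e^{C_1t})\sigma_l+4e^{-t/(9M)}.$$
Take $t=(\log p)/(8C_1)$ and use (7). ∎

*Proof of Proposition 4.* We may assume $k\le p^{c_0}$. By (3), replacing $Y$ by $Q(Y)$ increases the Bayes risk by at most $C/n$. It remains to hide the columns.

For sets $A\ni j$ of size at most $k$, we define a statistic $O_A$ and a notion of a *good* set. Subsets of good sets will be good.

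*Case (S).* Call $A$ good if it is independent, and put $O_A=x_{-(A\setminus\{j\})}$. Counting edges gives $P(B\text{ not good})\le Ck^2/p$. For good $B$, the data $(S_B,U_j)$ give the same posterior as $(O_B(x_i),Q(y_i))_i$. Indeed, given $x_{-B}$, the residual $u_j$ determines $x_j$ and is generated from it by independent randomization.

For $l\notin A$ with $A\cup\{l\}$ good, refresh $x_l$ from its conditional law given its neighbours. Conditions 1 and 2 hold with $O=O_A$, $O_l=O_{A\cup\{l\}}$, $a_l=\beta_l$ and $Z_l=x^l_l-x_l$. The variables $\zeta_l=E[x_l\mid x_{-l}]-x_l$ are bounded, and those with distinct non-adjacent indices are orthogonal. This gives condition 3.

*Case (G).* Call $A$ good if $\|\Theta_{AA}-I\|_F\le1/(2\sqrt k)$, and put $O_A=(x_{-A},u_j)$. Every row of $\Theta$ has squared norm at most $M^2$. Hence $E\|\Theta_{BB}-I\|_F^2\le Ck^2/p$, and $P(B\text{ not good})\le Ck^3/p$.

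Let $\xi=\Theta^{1/2}x\sim N(0,I)$, and let $v_l$ be the columns of $\Theta^{1/2}$. Let $P_A$ be the orthogonal projection onto $\operatorname{span}(v_l:l\in A)$. Observing $O_A$ is equivalent to observing $(I-P_A)\xi$ and $\langle v_j,\xi\rangle$. Passing to $O_{A\cup\{l\}}$ hides exactly the component of $\xi$ along
$$e_l=(I-P_A)v_l/\|(I-P_A)v_l\|.$$
Refresh this component with an independent standard normal. Then condition 1 holds, $Z_l\sim N(0,2)$, $\zeta_l=-\langle e_l,\xi\rangle$, and
$$a_l=\frac{\beta_l-\Theta_{lA}\Theta_{AA}^{-1}\beta_A}{\|(I-P_A)v_l\|}.$$

If $A\cup\{l\}$ is good, then $\|\Theta_{AA}^{-1}\|_{\rm op}\le2$ and $\|\Theta_{Al}\|_2\le1/(2\sqrt k)$. It follows that
$$\|(I-P_A)v_l\|^2\ge1/2,\qquad\|\Theta_{AA}^{-1}\Theta_{Al}\|_1\le1,$$
which gives condition 2. Summing over such $l$ gives $\sum_le_le_l^\top\preceq2(I-P_A)\Theta(I-P_A)\preceq2MI$, which gives condition 3.

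*Conclusion.* Build $\{j\}=B_1\subset\dots\subset B_k=B$ by adding uniformly random elements. The statistic $O_{B_1}$ determines $x$. For a fixed chain, the posterior means form a reverse martingale, so their mean squared increments add.

If $B$ is good, every $B_t$ is good. By Lemma 5, applied conditionally on $B_t$, step $t$ contributes at most $Cp^{1-c_0}/(p-k)$ on this event. The total is at most $Ckp^{-c_0}+Ck^3/p+C/n\le Ckp^{-c_0}$. ∎

## 5. The procedure and the proof of Theorem 1

### 5.1 Construction

Set
$$k=\lceil p^{c_0/2}\rceil,\qquad N=\lceil\log p\rceil,\qquad T=\sqrt{\tfrac12\log k},\qquad\Lambda=Tk^{1/4},$$
$$\varepsilon_0=N\sqrt{M/k}\,\Big(\tfrac12+\Lambda+\Lambda\sqrt{2\log L}\Big).$$
Then $\varepsilon_0\le Ck^{-1/4}\log^2p\le C/\log p$. Define
$$h(z)=\frac1T\int_{-T}^T\Big(1-\frac{|t|}T\Big)e^{t^2/2}\cos(tz)\,dt .$$
This function is $\Lambda$-Lipschitz. For $Z\sim N(0,1)$,
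$$Eh(\mu+Z)=K(\mu):=\Big(\frac{\sin(T\mu/2)}{T\mu/2}\Big)^2\in[0,1],\qquad K(0)=1.\tag{8}$$

The procedure has four steps.

**1. Mask.** Randomly permute $[p]$ and cut it into blocks of predetermined sizes in $[k,2k)$. For $j$ in an admissible block $B$, compute $P(\beta_j=0\mid S_B,U_j)$ in the working model, using any fixed version. Round it up to a value $\bar f_j\in\{1/N,\dots,1\}$. In inadmissible blocks, put $\bar f_j=1$. Form the bins $A_m=\{j:\bar f_j=m/N\}$.

**2. Estimate the number of nulls in each bin.** For $j$ in an admissible block $B$, let $w_{jm}$ be the probability that $\bar f_j=m/N$ when $S_B$ is held fixed and $U_j$ is replaced by an independent $N(0,I_n)$ vector. Put
$$z_j=n^{-1/2}\sum_i\operatorname{sgn}(y_i)u_{ij},\qquad h_j=h(z_j).$$
In inadmissible blocks, put $w_{jm}=\mathbf 1\{m=N\}$ and $h_j=1$. Set $\widehat V_m=\sum_jw_{jm}h_j$.

**3. Measure the disagreement with the posterior.** Put
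$$\Delta=\frac1p\Big(\|\bar f-f\|_1+\sum_m\big(\widehat V_m-\tfrac mN|A_m|\big)_+\Big),\qquad\kappa=\sqrt{\Delta+\varepsilon_0}.$$

**4. Select.** Run $R^\circ$ with independent randomness, and let $r=|R^\circ|$. Let $R'$ consist of the $r$ variables with the smallest $\bar f_j$, breaking ties uniformly at random. If $r\ge\kappa p$, output $\widehat R=R'$ with probability $(\alpha-\sqrt{\varepsilon_0})_+/(\alpha+\kappa)$. In all other cases, output $\emptyset$.

### 5.2 Calibration under an arbitrary response

Fix any $P\in\mathcal M$, and put $\mu_j=E_Pz_j$. A rounded response carries at most $\log L$ nats of information about a block. Since $k\gg\log L$, the scores in that block must be nearly Gaussian.

**Lemma 6.** Let $B$ be any admissible set.

(a) The family $(U_j)_{j\in B\cap\mathcal H_0}$ is independent of $S_B$. In particular, $\mu_j=0$ for every null $j$.

(b) On an extended probability space there is $G\sim N(0,\Gamma_B)$, independent of $S_B$, such that
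$$E_P\|z_B-\mu_B-G\|^2\le2M\log L.$$

*Proof.* (a) Let $B_0=B\cap\mathcal H_0$. Given $x_{-B_0}$, the law of $x_{B_0}$ is equivalent to a product measure. The conditional law of $y$ given $x$ is almost everywhere constant in each coordinate of $B_0$ separately. By Fubini's theorem it is constant in them jointly. Thus $y\perp x_{B_0}\mid x_{-B_0}$. Together with (4), this shows that $u_{B_0}$ is independent of $(x_{-B_0},y)$.

(b) For one row, write $S=(x_{-B},Q(y))$. By (4),
$$E_P\mathrm{KL}\big(\operatorname{law}(u_B\mid S)\,\|\,N(0,\Gamma_B)\big)=I(u_B;Q(y)\mid x_{-B})\le\log L.$$
Talagrand's inequality [17] states that
$$W_2^2(\nu,N(0,\Gamma))\le2\|\Gamma\|_{\rm op}\mathrm{KL}(\nu\|N(0,\Gamma)).$$
Coupling conditionally on $S$ gives $\gamma\sim N(0,\Gamma_B)$, independent of $S$, with $E_P\|u_B-\gamma\|^2\le2M\log L$.

Do this independently in each row, and put $G=n^{-1/2}\sum_i\operatorname{sgn}(y_i)\gamma_i$. The signs are functions of $S_B$, so $G$ has law $N(0,\Gamma_B)$ given $S_B$. The vector $z_B-G$ is a normalized sum of i.i.d. vectors and has mean $\mu_B$. Its total variance is at most $2M\log L$. ∎

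Let $V_m=|A_m\cap\mathcal H_0|$. Put $K_j=K(\mu_j)$ in admissible blocks, and $K_j=1$ otherwise.

**Lemma 7.** For every $P\in\mathcal M$,
$$E_P\sum_m\Big|\widehat V_m-V_m-\sum_{j\notin\mathcal H_0}w_{jm}K_j\Big|\le\varepsilon_0p.$$

*Proof.* Fix the partition and $m$. Since $K_j=1$ for nulls, the expression inside the absolute value is the sum over blocks of
$$\sum_{j\in B}w_{jm}(h_j-K_j)+\sum_{j\in B\cap\mathcal H_0}\big(w_{jm}-\mathbf 1\{j\in A_m\}\big).\tag{9}$$
Both sums vanish for inadmissible blocks. Fix an admissible block. Its weights $w_{jm}\in[0,1]$ are functions of $S_B$.

In the first sum, replace $z_j$ by $\mu_j+G_j$. By Lemma 6(b), this costs at most $\Lambda\sqrt{2M|B|\log L}$ in $L^1$. Given $S_B$, the resulting sum is centered by (8). Its variance is at most $M\Lambda^2|B|$ by the Gaussian Poincaré inequality.

In the second sum, condition on $S_B$ and use Lemma 6(a). Each term is a centered function of $U_j$ with variance at most $1/4$. Expand it as $\sum_{\nu\ne0}c_{j\nu}H_\nu(U_j)$ in orthonormal Hermite polynomials on $\mathbb R^n$. These satisfy
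$$E[H_\nu(U_j)H_{\nu'}(U_l)]=\mathbf 1\{\nu=\nu'\}(\Gamma_B)_{jl}^{|\nu|}.$$
Every positive integer entrywise power of $\Gamma_B$ has norm at most $M$, by the Schur product theorem. So the variance of the sum is at most $M\sum_{j,\nu}c_{j\nu}^2\le M|B|/4$.

Thus (9) has $L^1$ norm at most $\sqrt{M|B|}\,(\frac12+\Lambda+\Lambda\sqrt{2\log L})$. Sum over $m$ and $B$, using $\sum_B\sqrt{|B|}\le p/\sqrt k$. ∎

### 5.3 Validity

Let $\Xi=\sum_m(V_m-\widehat V_m)_+$. Since $K_j\ge0$, Lemma 7 gives $E_P\Xi\le\varepsilon_0p$.

Condition on steps 1–3 and on $R^\circ$. All members of $A_m$ enter $R'$ with the same probability $t_m\in[0,1]$. Moreover, $\sum_mt_m\frac mN|A_m|$ is the sum of the $r$ smallest $\bar f_j$, so it is at most $\sum_{j\in R^\circ}\bar f_j$. The expected number of nulls in $R'$ is therefore
$$\sum_mt_mV_m\le\sum_{j\in R^\circ}f_j+p\Delta+\Xi.$$

On the event $r\ge\kappa p$, divide by $r$, and then average over $R^\circ$. Since $\alpha_{R^\circ}(D)\le\alpha$ and $\Delta\le\kappa^2$,
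$$E_P[\mathrm{FDP}(\widehat R)\mid D,\text{ steps 1–3}]\le\frac{(\alpha-\sqrt{\varepsilon_0})_+}{\alpha+\kappa}\Big(\alpha+\kappa+\frac\Xi{\kappa p}\Big).$$
If $\sqrt{\varepsilon_0}\ge\alpha$, this is zero. Otherwise, because $\kappa\ge\sqrt{\varepsilon_0}$, its expectation is at most
$$\alpha-\sqrt{\varepsilon_0}+\frac{E_P\Xi}{p\sqrt{\varepsilon_0}}\le\alpha.$$
So $\widehat R$ is valid.

### 5.4 Power

**Lemma 8.** In the working model, given a regular $\beta$, we have $|\mu_j|\ge c\sqrt{n/p}\,|\beta_j|$. This holds for any sample size $n$.

*Proof.* The function $\psi(\eta)=E[\operatorname{sgn}y\mid\eta]$ has a positive, continuous and bounded derivative. Also $\mu_j=\sqrt n\,E[\psi(\eta)u_j\mid\beta]$, and $P(\eta^2\le2M\mid\beta)\ge1/2$.

In case (G), Gaussian integration by parts gives $\mu_j=\sqrt{n/p}\,\beta_jE[\psi'(\eta)\mid\beta]$. The claim follows.

In case (S), condition on $x_{-j}$ and take two independent copies $(x_j,u_j,\eta)$ and $(x_j',u_j',\eta')$. The conditional mean of $\psi(\eta)u_j$ equals
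$$\tfrac12E[(\psi(\eta)-\psi(\eta'))(u_j-u_j')].$$
By monotonicity, the integrand is zero or has the sign of $\beta_j$. On an event for $x_{-j}$ of probability at least $1/2$, we have $|\eta|,|\eta'|\le C$. On that event the absolute value of the integrand is at least $c|\beta_j|p^{-1/2}|x_j-x_j'||u_j-u_j'|$.

The design assumptions give $E|x_j-x_j'|\ge M^{-2}$. Hence, for a small constant $t>0$,
$$E|x_j-x_j'||u_j-u_j'|\ge t\big(M^{-2}-2M\,P(|u_j-u_j'|<t)\big)\ge c.\qquad∎$$

The same computation shows that $\mu_j\ne0$ whenever $\beta_j\ne0$, whether or not $\beta$ is regular. So $\mathcal H_0=\{j:\beta_j=0\}$ in the working model. Since $K(\mu)\le\min\{1,4/(T\mu)^2\}$ and $T^2\ge c\log p$, Lemma 8 also gives
$$\frac1pE\sum_{j:\beta_j\ne0}K(\mu_j)\le C\max\{1,p/n\}\,b(\Pi)+C/p.\tag{10}$$

By Proposition 4 with $g=\mathbf 1\{\beta_j=0\}$, and because a given block is inadmissible with probability at most $Ck^2/p$,
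$$E\|\bar f-f\|_1\le Cp/\log p.\tag{11}$$

Given $D$ and the randomness in steps 1–3, the posterior mean of $V_m$ is $\sum_{j\in A_m}f_j$. Jensen's inequality, Lemma 7, the identity $\sum_mw_{jm}=1$ and (10) give
$$\sum_mE\Big(\widehat V_m-\sum_{j\in A_m}f_j\Big)_+\le\sum_mE(\widehat V_m-V_m)_+\le\varepsilon_0p+E\sum_{j\notin\mathcal H_0}K_j\le Cp\Big(b(\Pi)+\frac1{\log p}\Big).$$
Since $\frac mN|A_m|=\sum_{j\in A_m}\bar f_j$, this and (11) imply $E\kappa^2\le C(b(\Pi)+1/\log p)$.

The sets $R'$ and $R^\circ$ have equal size, and
$$\sum_{j\in R'}f_j\le\sum_{j\in R^\circ}f_j+2\|\bar f-f\|_1.$$
Thus $\mathrm{Pow}(R')\ge\mathrm{Pow}(R^\circ)-C/\log p$. Discarding sets with $r<\kappa p$ costs at most $E\kappa$. The final coin discards the set with probability at most $2\kappa/\alpha$. This proves Theorem 1. ∎

## 6. Proof of Theorem 2

### Part (a)

The lower bound is Theorem 1. For the upper bound, let $R$ be valid for $n$ samples. Put $n'=\lceil\varepsilon p\rceil$ and fix $\lambda\in(0,1)$.

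We use the first $n$ rows to build a list that reproduces every likely behaviour of $R$. We use the other $n'$ rows to choose from the list.

**Step 1: the list.** Condition on a regular $\beta$, and let $\mathcal Z=(X,Q(Y))$. Write $\widetilde R(\mathcal Z)=R(X,Y')$. By (3), the output laws of $\widetilde R$ and $R$ are within $C/n$ in total variation.

For $A\subseteq[p]$, put $V(A)=|A\cap\mathcal H_0|$, and call $(|A|,V(A))/p$ its *type*. Partition $[0,1]^2$ into a fixed finite number of cells of side at most $\lambda^2$. For a given cell, let $F(\mathcal Z)$ be the conditional probability that the type of $\widetilde R(\mathcal Z)$ lies in it. Call the cell *likely* if $E[F\mid\beta]\ge n^{-1/2}$. The other cells have total probability $o(1)$.

Let $\mathsf T_t$ be the Markov operator that independently replaces each row of $\mathcal Z$, with probability $1-e^{-t}$, by a fresh row from the same law. Reverse hypercontractivity [11] states that, for nonnegative $F$,
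$$\|\mathsf T_tF\|_{a'}\ge\|F\|_a\qquad\text{if }a'<a<1\text{ and }t\ge\log\frac{1-a'}{1-a}.$$
The statement in [11] is for finite product spaces. It extends to bounded $F$ on our space by conditioning on finite product $\sigma$-fields and taking limits.

Take $t=n^{-1/2}$ and $a=-a'=t/3$. Since $F^a\ge F$, a likely cell satisfies $E[(\mathsf T_tF)^{-a}\mid\beta]\le\sqrt n$. By Markov's inequality, with probability at least $1-n^{-1/2}$,
$$\mathsf T_tF(\mathcal Z)\ge\exp(-3\sqrt n\log n).\tag{12}$$

The operator $\mathsf T_t$ depends on $\beta$. Let $\mathsf T'$ instead draw each replacement row from the product of $P_X$ and the uniform law on the $L$ labels. This can be done without knowing $\beta$, and the true row law has density at most $L$ with respect to that product.

For large $n$, the probability of more than $n^{3/5}$ replacements is at most $\exp(-n^{3/5})$. So, on the event (12),
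$$\mathsf T'F\ge L^{-n^{3/5}}\big(\mathsf T_tF-e^{-n^{3/5}}\big)\ge\exp(-Cn^{3/5}\log n).$$
Draw $\lceil\exp(p^{2/3})\rceil$ independent perturbations of $\mathcal Z$ from $\mathsf T'$, and apply $\widetilde R$ independently to each. With probability $1-o(1)$, uniformly over regular $\beta$, the resulting list contains a representative of every likely cell.

**Step 2: evaluating the list.** Compute the scores $z_j$ from the other $n'$ rows, and put $\widehat V(A)=\sum_{j\in A}h(z_j)$.

Partition $[p]$ into at most $M+1$ admissible sets $B$, using greedy colouring in case (S). Apply Lemma 6(b) to each set, with $n'$ in place of $n$, and write $z_B=\mu_B+G_B+d_B$. Given $\beta$, these variables are independent of the list. We have
$$|\widehat V(A)-V(A)|\le\sum_{j:\beta_j\ne0}K(\mu_j)+\Lambda\|d\|_1+\sum_B\Big|\sum_{j\in A\cap B}\big(h(\mu_j+G_j)-K(\mu_j)\big)\Big|.$$

The first term has mean $o(p)$ by (10). The second has mean $O(\Lambda\sqrt{p\log p})$. By Gaussian concentration, each inner sum in the third term is centered and sub-Gaussian with variance proxy $M\Lambda^2p$. Its expected maximum absolute value over the list is therefore at most $C\Lambda p^{5/6}$.

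Since $\Lambda\le p^{1/30}$ for large $p$, the largest error over the list has mean $o(p)$.

**Step 3: choosing from the list.** Choose a distribution $\nu$ on $\emptyset$ and on the listed sets of size at least $\lambda p$ that solves
$$\text{maximize }\sum_A\nu(A)\big(|A|-\widehat V(A)\big)\quad\text{subject to}\quad\sum_A\nu(A)\frac{\widehat V(A)}{|A|\vee1}\le\alpha+4\lambda.$$
Output $R^+\sim\nu$.

With probability $1-o(1)$, the vector $\beta$ is regular, every likely cell is represented, and all estimation errors are at most $\lambda^2p$. Work on this event.

Consider the distribution that gives each likely cell's probability to its representative, provided the representative has size at least $\lambda p$. It puts the remaining mass on $\emptyset$. If such a representative $A_*$ shares a cell with $A$, then
$$\widehat V(A_*)/|A_*|\le\mathrm{FDP}(A)+3\lambda.$$
Since $R$ is valid, this distribution is feasible for large $p$. Its objective value is at least $E[|R|-V(R)\mid\beta]-3\lambda p-o(p)$.

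The chosen $\nu$ therefore satisfies
$$\sum_A\nu(A)\mathrm{FDP}(A)\le\alpha+5\lambda,$$
$$\sum_A\nu(A)\big(|A|-V(A)\big)\ge E[|R|-V(R)\mid\beta]-4\lambda p-o(p).$$
Hence $\mathrm{Pow}(R^+)\ge\mathrm{Pow}(R)-4\lambda-o(1)$. By Jensen's inequality, $E(\alpha_{R^+}-\alpha)_+\le5\lambda+o(1)$.

Apply (1) with $n+n'$ samples, and let $\lambda\downarrow0$. All the error bounds are uniform in $R$ and $n$.

### Part (b)

The function $\mathrm{OPT}_{\rm freq}(n)$ is nondecreasing and lies in $[0,1]$. For $n\ge p/M+n'$, part (a) gives
$$|\mathrm{OPT}_{\rm freq}(n)-\mathrm{OPT}_{\rm post}(n)|\le\mathrm{OPT}_{\rm freq}(n)-\mathrm{OPT}_{\rm freq}(n-n')+o(1).$$
Summed over $n$, the right side telescopes to at most $n'+o(p)$. At most $n'+1$ sample sizes were omitted. Since $\varepsilon$ is arbitrary, the sum of the left side over all $n\in[p/M,Mp]$ is $o(p)$. Markov's inequality gives the claim.

### Part (c)

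Let $\Psi(r)$ be the sum of the $r$ smallest $f_j$. Weak convergence on $[0,1]$ implies $L^1$ convergence of quantile functions. So there is a deterministic function $\bar\Psi$ such that
$$\omega:=\max_r|\Psi(r)-\bar\Psi(r)|/p\to0\quad\text{in }L^1.$$

Suppose $E\alpha_R(D)\le\alpha$, and put $r=|R|$. Then
$$E[\Psi(r)/(r\vee1)]\le\alpha,\qquad p\,\mathrm{Pow}(R)\le E[r-\Psi(r)].$$
Draw $r'$ from the marginal law of $r$, independently of the data. If $r'\ge\lambda p$, select the $r'$ variables with the smallest $f_j$. Otherwise select nothing.

This rule has posterior FDR at most $\alpha+(\omega+E\omega)/\lambda$. Its power is at least $\mathrm{Pow}(R)-\lambda-2E\omega$. By (1), letting $\lambda\downarrow0$ after $p\to\infty$, we get $\mathrm{OPT}_{\rm post}\ge\mathrm{OPT}_{\rm Bayes}-o(1)$. Theorem 1 completes the proof. ∎

## 7. Proof of Theorem 3

We use the following result of Barbier, Krzakala, Macris, Miolane and Zdeborová [3, Theorem 2], specialized to the Gaussian channel.

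> Suppose $\sigma_p\equiv\sigma$ and $J$ has a unique maximizer $e_*$. If $\beta'$ is a draw from the posterior, then $|\beta^\top\beta'|/p\to q_*:=E\beta_0^2-e_*$ in probability.

By uniform integrability,
$$E(\beta^\top\beta'/p)^d\to q_*^d\qquad(d=2,4).\tag{13}$$

The limit (13) persists when $\sigma_p\to\sigma$. Indeed, its left side equals $p^{-d}E\|E[\beta^{\otimes d}\mid D]\|^2$, which is monotone in the noise level. The function $-\log(\sigma^2+e)$ has a strictly positive mixed derivative in $(e,\sigma^2)$. So the maximizers of $J$ are monotone in the noise level, and unique outside a countable set of levels. They converge to $e_*$ as the level tends to $\sigma$. Squeezing between nearby fixed levels gives (13).

The rest is a cavity argument. Fix $B=\{1,2,3,4\}$. Let $P_0$ be the model in which $\beta_B=0$ and the other coefficients are i.i.d. from $\pi$. Put $S=(X_{-B},Y)$ and $v=p\sigma_p^2$, and define
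$$A=X_{-B}\beta_{-B}/\sqrt v,\qquad W=Y/\sigma_p-A.$$
Under $P_0$, we have $W\sim N(0,I_n)$, and $X_B$ is independent of $(S,W)$.

Write $\langle\cdot\rangle$ for expectation over $W$ given $S$ under $P_0$. Put
$$\bar W=\langle W\rangle,\qquad\Omega=\operatorname{Cov}_0(W\mid S),\qquad\rho=\|\bar W\|^2/v,\qquad t=X_B^\top\bar W/\sqrt v.$$
By Jensen's inequality, $\rho\le\bar\rho:=2\delta/\sigma^2$ with probability tending to one.

**Step 1: the overlaps of the noise concentrate given $S$.** Condition on $X_{-B}$, and let $\widehat A(z)=E_0[A\mid A+W=z]$. Its Jacobian is $\Omega$. Its first two derivatives are, up to sign, conditional cumulants of $W$, so they have all moments.

Integrating by parts twice in $W$ gives
$$E_0\big[(\|W\|^2-n)\|A-\widehat A\|^2\big]=2E_0\|\Omega\|_F^2-2E_0\big[(A-\widehat A)^\top\nabla^2\widehat A\big],$$
where $\nabla^2$ is the componentwise Laplacian. The last term vanishes, because $\widehat A$ is the conditional mean.

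We have $\|A-\widehat A\|=\|W-\bar W\|$ and $E_0\|W-\bar W\|^4\le Cn^2$. Cauchy–Schwarz therefore gives
$$E_0\|\Omega\|_F^2\le Cn^{3/2}.$$
For conditionally independent copies $W^1,W^2$,
$$\big\langle((W^1-\bar W)^\top(W^2-\bar W))^2\big\rangle=\|\Omega\|_F^2,\qquad\big\langle(\bar W^\top(W^1-\bar W))^2\big\rangle\le\|\bar W\|^2\|\Omega\|_F.$$
It follows that
$$W^{1\top}W^2/v-\rho\to0,\qquad W^{1\top}\bar W/v-\rho\to0\quad\text{in probability}.\tag{14}$$

**Step 2: the likelihood ratio factorizes.** Fix $a\in\mathbb R^4$. The likelihood ratio of $\beta_B=a$ against $P_0$ is $\mathcal L=\langle H\rangle$, where
$$H=\exp\Big(\frac{W^\top X_Ba}{\sqrt v}-\frac{\|X_Ba\|^2}{2v}\Big).$$
We compare it with $\widetilde{\mathcal L}=\exp(a^\top t-\rho\|a\|^2/2)$. Let $\chi=\mathbf 1\{\|W\|^2\le2n\}$, and put
$$H_1=\chi\exp\Big(\frac{W^\top X_Ba}{\sqrt v}-\frac{\|a\|^2\|W\|^2}{2v}\Big).$$
Then $H-H_1\to0$ in probability, $H_1$ is bounded in $L^2$, $E_0H=1$ and $E_0H_1\to1$. Therefore
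$$E_0|\mathcal L-\langle H_1\rangle|\le E_0|H-H_1|=2E_0(H_1-H)_++o(1)\to0.$$

Integrating over $X_B$ gives
$$E_0[(\langle H_1\rangle-\widetilde{\mathcal L})^2\mid S]=\big\langle\chi^1\chi^2e^{\|a\|^2W^{1\top}W^2/v}\big\rangle-2\big\langle\chi e^{\|a\|^2W^\top\bar W/v}\big\rangle+e^{\|a\|^2\rho}.$$
On $\{\rho\le\bar\rho\}$ all the integrands are bounded. By (14), the right side tends to zero in probability. So $\mathcal L-\widetilde{\mathcal L}\to0$ in probability.

We have $E_0[\widetilde{\mathcal L}\mid S]=1$, and $\widetilde{\mathcal L}\mathbf 1\{\rho\le\bar\rho\}$ is bounded in $L^2$. Hence
$$E_0|\mathcal L-\widetilde{\mathcal L}|=2E_0(\widetilde{\mathcal L}-\mathcal L)_+\to0.$$

By dominated convergence over $a\sim\pi^{\otimes4}$, the law of $(\beta_B,D)$ is within $o(1)$ in total variation of
$$\pi^{\otimes4}(da)\,\widetilde{\mathcal L}\,P_0(dD).\tag{15}$$
Under (15), three facts hold.

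- $S$ has its $P_0$ law and is independent of $\beta_B$.
- Given $(S,\beta_B)$, we have $t\sim N(\rho\beta_B,\rho I_4)$.
- The posterior of $\beta_B$ given all of $D$ is the product of the four scalar posteriors proportional to $\exp(a_jt_j-\rho a_j^2/2)\,\pi(da_j)$.

If two joint laws are $o(1)$ apart in total variation, so are their posteriors on average. Truncation extends this to posterior means of polynomials in $\beta_B$, in $L^2$, because $\pi$ has all moments.

**Step 3: identifying $\rho$.** Let $\operatorname{mmse}(r)=E\operatorname{Var}(\beta_0\mid\sqrt r\beta_0+Z)$. This function is positive, continuous and strictly decreasing, and $I'=\operatorname{mmse}/2$.

By exchangeability and (15), for $d=2,4$,
$$E(\beta^\top\beta'/p)^d=E\big(E[\beta_1\cdots\beta_d\mid D]\big)^2+o(1)=E_0\big(E\beta_0^2-\operatorname{mmse}(\rho)\big)^d+o(1).$$
Together with (13), this gives
$$E_0\Big[\big((E\beta_0^2-\operatorname{mmse}(\rho))^2-q_*^2\big)^2\Big]\to0.$$
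So $\operatorname{mmse}(\rho)\to e_*$ in probability. Since $\rho\le\bar\rho$ with high probability, $\rho$ converges in probability to a finite $\rho_*$ with $\operatorname{mmse}(\rho_*)=e_*$. In particular, $0<e_*\le\operatorname{Var}\beta_0$.

For $0<e\le\operatorname{Var}\beta_0$, the infimum in $J(e)$ is attained at $r=\operatorname{mmse}^{-1}(e)$. Thus the left derivative of $J$ at $e_*$ is
$$\frac{\rho_*}2-\frac\delta{2(\sigma^2+e_*)}.$$
It is nonnegative, because $e_*$ is a maximizer. This forces $\rho_*>0$, and hence $e_*<\operatorname{Var}\beta_0$. So $e_*$ is an interior maximizer and the derivative vanishes. That is, $\rho_*=\tau_*^{-2}$.

**Step 4: conclusion.** By (15), the pairs $(\mathbf 1\{\beta_j=0\},f_j)$ for $j=1,2$ converge jointly in law to two independent copies of $(\mathbf 1\{\beta_0=0\},\ell)$. By exchangeability, the empirical average of any bounded continuous function of these pairs has the claimed limiting mean and vanishing variance. This proves the first assertion.

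The model satisfies the assumptions of Section 2 for a large enough $M$, and $b(\Pi)\to0$ by dominated convergence. Theorems 1 and 2(c) give the second assertion. ∎
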